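\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\strong}[1]{\overset{\mathcal{L}(#1)}{\Longrightarrow}}
\newcommand{\weak}[1]{\overset{#1}{\Longrightarrow}}

\title{Weak Convergence to Arbitrary Self-Similar Processes for Smooth Dynamical Systems}
\author{Claude}
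\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine which c\`adl\`ag processes occur as limits in weak invariance principles for smooth dynamical systems. A nonzero limit of centred Birkhoff sums with normalisation $n^H$, $H>0$, must be self-similar with stationary increments, and $H$ must be less than $1$. We prove that there is no further restriction. There is a single $C^\infty$ volume-preserving diffeomorphism, with the Kolmogorov property, for which every such process is the limit in the Skorohod $\cM_1$ topology of the Birkhoff sums of some $C^\infty$ observable. The same holds for an explicit flow of zero entropy on a closed $5$-manifold. In particular, fractional Brownian motion of every Hurst index arises from smooth deterministic dynamics. The proof combines a realisation theorem, valid for every aperiodic ergodic system, with an inducing construction that converts rough observables into smooth ones.
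\end{abstract}

\textbf{Keywords:} Functional limit theorems, self-similar processes, fractional Brownian motion, L\'evy processes, induced dynamical systems

\textbf{MSC codes:} 37A50; 37C40, 37D30, 60F17, 60G18

\section{Introduction}

A weak invariance principle (WIP) asserts that the Birkhoff sums of an observable, rescaled in time and space, converge weakly to a stochastic process. For H\"older observables of strongly chaotic systems, the normalisation is $n^{1/2}$ and the limit is Brownian motion, see for instance~\cite{DP84,MN05}.

Slower mixing leads to anomalous diffusion. Stable laws for intermittent interval maps were obtained by Gou\"ezel~\cite{G04} and Zweim\"uller~\cite{Z03}. Melbourne \& Zweim\"uller~\cite{MZ15} proved the corresponding WIP: the normalisation is $n^{1/\alpha}$, the limit is an $\alpha$-stable L\'evy process, and convergence takes place in the Skorohod $\cM_1$ topology. The theory now covers billiards with cusps~\cite{JZ18,MV20,LPZ26}, vector-valued observables and fast-slow systems~\cite{CFKM20,CKM24}, and local limit theorems~\cite{MPT26}.

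The stable L\'evy processes in these results have independent increments. This reflects the method, which is to induce to a Gibbs-Markov map, where sums of regular observables have the same limit laws as sums of independent random variables~\cite{G10}. Many of the standard models of anomalous diffusion have dependent increments, the best known being fractional Brownian motion~\cite{MvN68}. A few processes with dependent increments are known to occur for smooth systems. Examples are the Kesten-Spitzer process~\cite{KS79} for certain skew products~\cite{LeB06,DDKN22}, and the limits found by Bufetov \& Forni~\cite{BF14} for horocycle flows. To our knowledge, there has been no example of a $C^\infty$ system on a compact manifold with a $C^\infty$ observable whose limit is a fractional Brownian motion other than Brownian motion.

This raises the question of which processes can be the limit in a WIP for a smooth system. A necessary condition goes back to Lamperti~\cite{Lam62}: the limit is self-similar with stationary increments.

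If smoothness is dropped, a good deal is known in the converse direction. Every aperiodic ergodic system has observables satisfying the central limit theorem (Burton \& Denker~\cite{BD87}) and the WIP (Voln\'y~\cite{V99}). It also has observables converging to certain self-similar processes with a spectral representation, including fractional Brownian motion (Lacey~\cite{L91}), and to stable L\'evy processes (Kosloff \& Voln\'y~\cite{KV23}). Arbitrary one-dimensional limit laws were realised by Thouvenot \& Weiss~\cite{TW12}, see also~\cite{AW18}. These observables are measurable or continuous; over circle rotations, H\"older examples were given in~\cite{L93}. In the smooth category, work has concentrated on the central limit theorem. Its relation to other ergodic properties was studied by Dolgopyat, Dong, Kanigowski \& N\'andori~\cite{DDKN22}, and Dolgopyat, Fayad \& Kanigowski~\cite{DFK22} constructed analytic flows of zero entropy which satisfy the classical central limit theorem.

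In this paper, we answer the question by showing that Lamperti's condition is sufficient, and that one dynamical system serves for all limits. Given a map $T$ and an observable $\phi$, write $\phi_n=\sum_{j=0}^{n-1}\phi\circ T^j$. A process $W=(W(t))_{t\ge0}$ is \emph{$H$-self-similar with stationary increments} (\emph{$H$-sssi}) if
\[
W(c\,\cdot)=_d c^HW \quad\text{and}\quad W(s+\cdot)-W(s)=_d W \qquad\text{for all } c>0,\ s\ge0 .
\]

\begin{theorem}\label{thm-main}
There is a $C^\infty$ volume-preserving diffeomorphism $T$ of a closed $7$-manifold, partially hyperbolic and with the Kolmogorov property, for which the following holds. Let $H>0$, and let $W$ be an $\R^d$-valued process with c\`adl\`ag paths which is not almost surely zero. Then the following are equivalent.
\begin{itemize}
\item[(a)] There is a $C^\infty$ mean zero observable $\phi$ for $T$ such that $W_n(t)=n^{-H}\phi_{\lfloor nt\rfloor}$ converges weakly to $W$ in the $\cM_1$ topology.
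\item[(b)] The same convergence holds for some bounded mean zero observable of some ergodic probability-preserving transformation.
\item[(c)] $H<1$ and $W$ is $H$-sssi.
\end{itemize}
\end{theorem}

\begin{remark}\label{rmk-top}
If $W$ has continuous paths, then the convergence in (a) holds in the locally uniform topology. If $W$ has jumps, then $\cM_1$ cannot be replaced by the standard $\mathcal J_1$ topology, since the observable is bounded (cf.\ \cite{MZ15}). No moment, mixing or ergodicity assumption is made on the increments of $W$.
\end{remark}

Theorem~\ref{thm-main} is deduced from the analogous statement for an explicit flow of zero entropy on a closed $5$-manifold (Theorem~\ref{thm-smooth}), in which $n^H$ may be replaced by any regularly varying function of index $H$. Along the way we show that every aperiodic ergodic system realises every process as in (c) by a bounded measurable observable (Theorem~\ref{thm-meas}).

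The proof has two parts. In the first, we build the observable as a sum of coboundaries supported on Rokhlin towers, as is usual in this subject~\cite{BD87,V99,TW12,KV23}. Each coboundary imitates $W$ on a band of time scales. A general $W$ is not a sum of independent pieces living on different scales, so the imitation fails where two bands meet. We deal with this by making the ends of the bands random. Then any given time scale lies well inside one band with high probability.

For the horocycle flow, all the towers can be obtained from a slowly growing supply of them by applying the geodesic flow. The resulting observable is a series of Weierstrass type. It is H\"older, but its $j$'th term looks smooth only after magnification by $2^j$. In the second part of the proof, we show that such a series is cohomologous to the \emph{induced} version of a $C^\infty$ observable for a larger system. The mechanism is intermittency. During a long passage near a neutral point, the larger system applies the geodesic flow for time $j$, reads off the $j$'th term, and then undoes the magnification. Such passages are only polynomially rare, while the $j$'th term is exponentially small, and this gap pays for infinitely many derivatives. The WIP then passes from the induced system to the full system as in~\cite{MZ15}.

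The neutral point that we use is of the type introduced by Kochergin~\cite{Ko75}, and a Kochergin flow driving a hyperbolic flow appears already in~\cite{DFK22}. In our construction the driving function is an unbounded coboundary, and the hyperbolic flow is used only as a magnifier.

The paper is laid out as follows. The two realisation theorems are stated in Section~\ref{sec-state}. Theorem~\ref{thm-meas} is proved in Section~\ref{sec-meas} and Theorem~\ref{thm-smooth} in Section~\ref{sec-smooth}. Section~\ref{sec-ex} contains examples, and the proof of Theorem~\ref{thm-main}.

\section{Realising a weak invariance principle}\label{sec-state}

We collect some standard facts in Subsection~\ref{sec-prelim} and state the main results in Subsection~\ref{sec-results}.

\subsection{Preliminaries}\label{sec-prelim}

\textbf{Notation.} We write $a\ll b$ if $a\le Cb$ for a constant $C$. For a flow $f_t$ and an observable $\phi$, set $\phi_t=\int_0^t\phi\circ f_s\,ds$. For a map, set $\phi_t=\phi_{\lfloor t\rfloor}$. As in~\cite{MZ15}, $\weak{P}$ denotes convergence in distribution with respect to the probability measure $P$, and $\strong{\mu}$ means that $\weak{P}$ holds for every probability measure $P$ absolutely continuous with respect to $\mu$.

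\medskip\noindent
\textbf{Skorohod space.} Let $\cD$ be the space of c\`adl\`ag paths $[0,\infty)\to\R^d$ with the (strong) $\cM_1$ topology~\cite[Chapter~12]{Whitt}. We use the usual metric $\int_0^\infty e^{-R}(1\wedge d_R)\,dR$, where the $\cM_1$ distance $d_R$ on $[0,R]$ is at most the uniform distance on $[0,R]$. Hence errors that tend to zero locally uniformly in probability do not affect weak convergence.

Let $\osc(w;\eta,R)$ be the supremum of the distance from $w(t_2)$ to the segment joining $w(t_1)$ and $w(t_3)$, taken over $0\le t_1\le t_2\le t_3\le R$ with $t_3-t_1\le\eta$. By~\cite[Theorem~12.5.1]{Whitt}, $w_n\to w$ in $\cD$ if and only if $w_n(t)\to w(t)$ for $t=0$ and for all continuity points $t$ of $w$, and
\[
\lim_{\eta\to0}\limsup_{n\to\infty}\osc(w_n;\eta,R)=0\quad\text{for all }R>0 .
\]

For $w\in\cD$ and $\delta>0$, let $w^\delta$ be the path that agrees with $w$ on $\{0,\delta,2\delta,\dots\}$ and is linear in between.

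\begin{lemma}[Interpolation]\label{lem-interp}
Let $w\in\cD$ with $w(0)=0$. If $0\le\delta'\le\delta$ and $\delta\to0$, then $w^\delta(\delta'+\cdot)-w^\delta(\delta')\to w$ in $\cD$.
\end{lemma}

\begin{proof}
Convergence at $0$ and at continuity points is clear. Given $\varepsilon,R>0$, choose $\eta\in(0,1)$ such that on each interval of length $3\eta$ in $[0,R+3]$, the path $w$ is within $\varepsilon$ of a step function with at most one jump. The interpolant of such a step function moves monotonically along a segment. Hence $\osc(w^\delta;\eta,R+\delta)\le2\varepsilon$ for $\delta<\eta$.
\end{proof}

\begin{lemma}[Time change]\label{lem-time}
Suppose that $W_\lambda\weak{P}W$ in $\cD$ as $\lambda\to\infty$. Let $v_\lambda$ be random nondecreasing c\`adl\`ag functions with $v_\lambda(0)=0$, converging locally uniformly to $t\mapsto ct$ almost surely, where $c>0$ is constant. Then $W_\lambda\circ v_\lambda\weak{P}W(c\,\cdot)$.
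\end{lemma}

\begin{proof}
This is the argument of~\cite[Lemma~3.4]{MZ15}. The pair $(W_\lambda,v_\lambda)$ converges jointly, since the limit of $v_\lambda$ is deterministic. Composition is continuous at pairs whose second member is continuous and strictly increasing~\cite[Theorem~13.2.3]{Whitt}.
\end{proof}

\begin{lemma}[Initial distribution]\label{lem-strong}
Let $\phi$ be a bounded observable for an ergodic transformation or flow on a standard probability space with measure $\mu$. Let $W_\lambda(t)=\phi_{\lambda t}/B(\lambda)$, where $B(\lambda)\to\infty$. If $W_\lambda\weak{P}W$ for one absolutely continuous probability measure $P$, then $W_\lambda\strong{\mu}W$.
\end{lemma}

\begin{proof}
Let $T$ be the transformation or, in the case of a flow, an ergodic time-$t_0$ map. Then $W_\lambda\circ T-W_\lambda\to0$ uniformly, and~\cite[Theorem~1]{Z07} applies.
\end{proof}

\noindent
\textbf{Rokhlin towers.} Let $u_t$ be an aperiodic ergodic measure-preserving flow on a standard probability space $(\Omega,\nu)$. A \emph{tower of height $L$} is a Borel set $E$ (the \emph{base}) with a finite measure $m$, such that $(e,t)\mapsto u_te$ is injective on $E\times[0,L)$ and carries $m\times{\rm Lebesgue}$ to the restriction of $\nu$ to its image. By the Rokhlin lemma for flows~\cite{Lind75}, there are towers of any given height whose measure is arbitrarily close to $1$. The measure $m$ is nonatomic, because orbit segments are null.

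\subsection{Statement of the main results}\label{sec-results}

Throughout this subsection, $0<H<1$, the process $W$ is an $H$-sssi random element of $\cD$, and $B$ is regularly varying of index $H$. We say that an $\R^d$-valued observable $\phi$ for a system with invariant measure $\mu$ \emph{realises} $(W,B)$ if
\[
\Big(\frac{\phi_{\lambda t}}{B(\lambda)}\Big)_{t\ge0}\ \strong{\mu}\ W\quad\text{in $\cD$, as }\lambda\to\infty .
\]

\begin{theorem}[\textbf{Measurable realisation}]\label{thm-meas}
Every aperiodic ergodic measure-preserving transformation or flow on a standard probability space has a bounded mean zero observable that realises $(W,B)$.
\end{theorem}

Next we define the smooth flow. Let $S$ be the unit tangent bundle of a closed hyperbolic surface, with normalised Liouville measure $\nu$. Let $a_s$ be the geodesic flow and $u_t$ the stable horocycle flow, with generators $A$ and $U$. We choose the speed of $a_s$ so that
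\begin{equation}\label{eq-comm}
a_s\circ u_t=u_{2^{-s}t}\circ a_s .
\end{equation}
Both flows preserve $\nu$. The horocycle flow is mixing~\cite{Mar78} and has zero entropy~\cite{Gur61}.

Let $\T=\R/4\Z$, represented by $[-2,2]$, and let $\omega=4\sqrt2$. Let $Y$ be the torus obtained from $[-2,2]\times\T$ by identifying $(2,y_2)$ with $(-2,y_2+\omega)$. Choose $C^\infty$ monotone functions $\beta$ and $\tilde h$ on $(0,\infty)$ such that
\[
\beta(\rho)=\rho^2,\ \ \tilde h(\rho)=\rho^{-1}\quad\text{for }\rho\le\tfrac12,
\qquad
\beta(\rho)=1,\ \ \tilde h(\rho)=0\quad\text{for }\rho\ge1 .
\]
For $y=(y_1,y_2)$, define
\[
\Psi(y)=y_2\,\beta(|y|^2),\qquad X_0=(\partial_2\Psi,\,-\partial_1\Psi),\qquad h(y)=\tilde h(|y|^2).
\]
Outside the unit disc, $X_0=(1,0)$. So $X_0$ is a smooth area-preserving vector field on $Y$. The function $h$ is smooth except at the origin, where it blows up. A direct calculation gives
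\begin{equation}\label{eq-rho}
X_0(|y|^2)=2y_1\,\beta(|y|^2),\qquad\text{so that}\qquad X_0h=-2y_1\quad\text{for }0<|y|^2\le\tfrac12 .
\end{equation}
Hence $\kappa=X_0h$ extends to a $C^\infty$ function on $Y$. Finally, let $b=b(y_1)$ be a smooth function supported in $(1,2)$ with integral $1$.

On $M=Y\times S$, let $f_t$ be the flow generated by
\begin{equation}\label{eq-flow}
X_0+\kappa(y)\,A+b(y_1)\,U .
\end{equation}
It is $C^\infty$ and preserves the product $\mu$ of normalised area and $\nu$.

\begin{theorem}[\textbf{Smooth realisation}]\label{thm-smooth}
The flow $f_t$ is ergodic and has zero entropy with respect to $\mu$. For every pair $(W,B)$ as above, there is a $C^\infty$ mean zero observable $\phi:M\to\R^d$ that realises $(W,B)$.
\end{theorem}

\begin{remark}[Scope]
The flow does not depend on $(W,B)$, but the observable is built for the purpose and we make no claim about typical observables. It vanishes to infinite order on $\{0\}\times S$, so it is not real-analytic. We do not know whether the theorem holds in the analytic category. Normalisations $B$ of index $0$ or $1$ are not treated.
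\end{remark}

The hypotheses on $W$ are necessary. We include the argument, which is essentially that of~\cite{Lam62}.

\begin{proposition}[\textbf{Necessity}]\label{prop-nec}
In Theorem~\ref{thm-main}, (b) implies (c).
\end{proposition}

\begin{proof}
If $H\ge1$, then $W_n\to0$ locally uniformly almost surely by the ergodic theorem, and this is excluded. For integers $k\ge1$, we have $W_n(k\,\cdot)=k^HW_{kn}$. Hence $W(c\,\cdot)=_dc^HW$ for rational $c>0$, and by right continuity for all $c>0$. The set of times at which $W$ jumps with positive probability is countable and invariant under scaling, so it is empty. Therefore all finite-dimensional distributions of $W_n$ converge. Stationarity of the increments follows from
$W_n(s+t)-W_n(s)=W_n(t)\circ T^{\lfloor ns\rfloor}+O(n^{-H})$, where $T$ is the transformation in (b).
\end{proof}

\section{Proof of Theorem~\ref{thm-meas}}\label{sec-meas}

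In this section, $u_t$ is any aperiodic ergodic flow on a standard probability space $(\Omega,\nu)$. We prove a slightly stronger statement than Theorem~\ref{thm-meas}, namely Proposition~\ref{prop-layers}, which leaves room for the smoothing required in Section~\ref{sec-smooth}.

Replacing $B$ by an asymptotically equivalent function, we suppose that it is positive and continuous. Let $\epsilon=\frac12\min\{H,1-H\}$. By Potter's bounds~\cite[Theorem~1.5.6]{BGT},
\begin{equation}\label{eq-potter}
(t'/t)^{\epsilon}\ll B(t')/B(t)\ll (t'/t)^{1-\epsilon}\qquad\text{for }1\le t\le t' .
\end{equation}

\subsection{Decomposing into bands of scales}

Let $(V_l)_{l\ge0}$ be integers with $V_0=2$, $V_{l+1}-V_l\in\{0,1\}$ and $V_l\to\infty$. We call this sequence \emph{admissible} if
\begin{equation}\label{eq-adm}
\sup\Big\{\Big|\frac{B(ct)}{c^HB(t)}-1\Big|:\ t\ge2^l,\ 2^{-V_l^2}\le c\le2^{V_l^2}\Big\}\to0\quad\text{as }l\to\infty .
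\end{equation}
By the uniform convergence theorem~\cite[Theorem~1.5.2]{BGT}, every sequence that grows slowly enough is admissible. Fix an admissible sequence, and put
\[
J_0=2,\qquad J_{l+1}=J_l+V_l .
\]
Note that $J_l\ge l$ and $V_l\ll J_l^{1/2}$.

For an integer $s$, we write $w^{[s]}$ for the interpolant $w^{\delta}$ with $\delta=2^s$, and we call the intervals $[k2^s,(k+1)2^s]$, $k\ge0$, the \emph{$s$-cells}. Given integers $s<s'$ and $V$, and a path $w\in\cD$, define a path $D_{s,s',V}\,w$ as follows. On each $s'$-cell $I$,
\[
D_{s,s',V}\,w=\begin{cases} w^{[s]}-w^{[s']} & \text{if }\diam w(I)\le V2^{s'H},\\ 0&\text{otherwise.}\end{cases}
\]
In the second case we say that $I$ is \emph{discarded}. This path is continuous and piecewise linear, and it vanishes at the endpoints of all $s'$-cells. On $I$, both interpolants take values in the convex hull of $w(I)$. Hence
\begin{equation}\label{eq-D}
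|D_{s,s',V}\,w|_\infty\le V2^{s'H},\qquad \operatorname{Lip}(D_{s,s',V}\,w)\le 2\cdot2^{-s}\,V2^{s'H}.
\end{equation}

\subsection{Construction of the layers}\label{sec-layers}

For each $l\ge0$, we choose the following data.

\begin{itemize}
\item[(D1)] A Borel function $\sigma_l:\Omega\to\{J_l,\dots,J_{l+1}-1\}$ which is uniformly distributed and satisfies
\[
\nu\big(x:\ \sigma_l(u_tx)=\sigma_l(x)\text{ for all }|t|\le2^{J_l+V_l^2}\big)\ge1-1/V_l .
\]
\item[(D2)] A tower of height $2^{J_l+3V_l}$ and measure at least $1-1/V_l$, with base $E_l$.
\item[(D3)] A measurable map $e\mapsto w_e$ from $E_l$ to $\cD$ which, under the normalised measure on $E_l$, has the law of $W$ and is independent of $(\sigma_l(e),\sigma_{l+1}(e))$.
\end{itemize}

For (D1), take a very tall tower of measure close to $1$. Divide its base into $V_l$ sets of equal measure, and let $\sigma_l$ take a different value on the column over each. Divide the complement of the tower into $V_l$ sets of equal measure as well. For (D3), the pair $(\sigma_l,\sigma_{l+1})$ divides $E_l$ into finitely many sets. Each of those with positive measure is a nonatomic standard measure space, and so carries a map with the law of $W$.

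Define $G_l^0:\Omega\to\R^d$ to be zero outside the tower in (D2), and on the tower set
\[
G^0_l(u_te)=b_l\,\big(D_{\sigma_l(e),\sigma_{l+1}(e),V_l}\,w_e\big)(t),\qquad b_l=B(2^{J_l})\,2^{-J_lH},
\]
for $e\in E_l$ and $0\le t<2^{J_l+3V_l}$. Since $\sigma_{l+1}\le J_l+2V_l$, the interval $[0,2^{J_l+3V_l}]$ is a union of $\sigma_{l+1}(e)$-cells. Thus $G_l^0$ vanishes at both ends of each column and is Lipschitz along orbits. We denote the derivative along the flow by a dot. By~\eqref{eq-D},
\begin{equation}\label{eq-G0}
|G_l^0|\le V_l2^{2V_l}B(2^{J_l}),\qquad |\dot G_l^0|\le2V_l2^{2V_l}\,2^{-J_l}B(2^{J_l}).
\end{equation}

\begin{proposition}\label{prop-layers}
Let $G_l:\Omega\to\R^d$, $l\ge0$, be measurable and Lipschitz along orbits. Suppose that
\begin{gather}
|G_l|\le2^{4V_l}B(2^{J_l}),\qquad |\dot G_l|\le2^{4V_l-J_l}B(2^{J_l}),\label{eq-G1}\\
\|\dot G_l-\dot G_l^0\|_{L^1}\le2^{-V_l^2-J_l}B(2^{J_l}).\label{eq-G2}
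\end{gather}
Then $\psi=\sum_{l\ge0}\dot G_l$ is bounded, has mean zero, and realises $(W,B)$.
\end{proposition}

By~\eqref{eq-potter} and~\eqref{eq-G1}, $|\dot G_l|\ll2^{4V_l-\epsilon J_l}$. So the series for $\psi$ converges uniformly, and each term has mean zero. The rescaled process is
\[
W_\lambda(t)=\frac{\psi_{\lambda t}}{B(\lambda)}=\sum_{l\ge0}\frac{G_l\circ u_{\lambda t}-G_l}{B(\lambda)} .
\]
In the rest of the proof, $\lambda\to\infty$. We put $n=\log_2\lambda$, define $i=i(\lambda)$ by $J_i\le n<J_{i+1}$, and write $V=V_i$. Fix an integer $K\ge16/\epsilon$ and a time horizon $R>0$.

\subsection{Control of distant layers}

For $|l-i|\le K$, define
\[
Z_l(t)=\frac{G^0_l\circ u_{\lambda t}-G^0_l}{B(\lambda)} .
\]
For these values of $l$ and for large $\lambda$,
\begin{equation}\label{eq-near}
|V_l-V|\le K,\qquad |J_l-n|\le(K+1)(V+K)\le\tfrac12V_l^2 .
\end{equation}

\begin{lemma}\label{lem-far}
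$\sup_{[0,R]}\big|W_\lambda-\sum_{|l-i|\le K}Z_l\big|\to0$ in probability.
\end{lemma}

\begin{proof}
First let $l<i-K$. Then $J_i-J_l\ge KV_l$, so $4V_l\le\frac\epsilon2(J_i-J_l)$. By~\eqref{eq-potter} and the first bound in~\eqref{eq-G1}, the $l$'th term of $W_\lambda$ is
\[
\ll2^{4V_l-\epsilon(J_i-J_l)}\le2^{-\epsilon(J_i-J_l)/2}.
\]
The numbers $J_i-J_l$ are distinct integers, each at least $V_{i-1}$. So the sum of these terms is $\ll2^{-\epsilon V_{i-1}/2}\to0$.

Next let $l>i+K$. For large $\lambda$,
\[
J_l-J_{i+1}\ge V_{l-K}+\dots+V_{l-1}\ge K(V_l-K)\ge\tfrac12KV_l ,
\]
so $4V_l\le\frac\epsilon2(J_l-J_{i+1})$. By~\eqref{eq-potter} and the second bound in~\eqref{eq-G1}, the $l$'th term is bounded on $[0,R]$ by
\[
R\,2^{4V_l}\,\frac{\lambda}{2^{J_l}}\,\frac{B(2^{J_l})}{B(\lambda)}\ll2^{4V_l-\epsilon(J_l-J_{i+1})}\le2^{-\epsilon(J_l-J_{i+1})/2}.
\]
Again the sum tends to zero.

Finally let $|l-i|\le K$. On $[0,R]$, the $l$'th term differs from $Z_l$ by at most $B(\lambda)^{-1}\int_0^{\lambda R}|\dot G_l-\dot G_l^0|\circ u_s\,ds$. By~\eqref{eq-G2}, \eqref{eq-potter} and~\eqref{eq-near}, the expectation of this quantity is $\ll2^{|J_l-n|-V_l^2}\le2^{-V_l^2/2}\to0$. There are only $2K+1$ such terms.
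\end{proof}

\subsection{Convergence of the remaining layers}

Let $\Omega_\lambda$ be the set of $x\in\Omega$ such that, for every $l$ with $|l-i|\le K+1$,
\begin{itemize}
\item $x$ lies in the $l$'th tower and in the set displayed in (D1), and
\item $|\sigma_l(x)-n|\ge\sqrt V$.
\end{itemize}
Since $\sigma_l$ is uniformly distributed over $V_l$ values, $\nu(\Omega\setminus\Omega_\lambda)\ll V^{-1/2}\to0$.

Let $|l-i|\le K$. By~\eqref{eq-near}, $2^{J_l+3V_l}+\lambda R\le2^{J_l+V_l^2}$ for large $\lambda$. Hence if $x\in\Omega_\lambda$, and $e\in E_l$ is the base point of any column that meets the orbit segment $\{u_tx:0\le t\le\lambda R\}$, then
\begin{equation}\label{eq-const}
\sigma_l(e)=\sigma_l(x),\qquad\sigma_{l+1}(e)=\sigma_{l+1}(x).
\end{equation}

For $x$ in the $l$'th tower, write $x=u_{t_0}e$ with $e\in E_l$, and put $s=\sigma_l(e)$, $s'=\sigma_{l+1}(e)$. Define three subsets of the tower by
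\begin{gather*}
A_l^-=\{s'\le n-\sqrt V\},\qquad A_l^+=\{s\ge n+\sqrt V\},\\
A_l=\{s\le n-\sqrt V,\ s'\ge n+\sqrt V\}.
\end{gather*}
The sequence $\sigma_l(x)$ is strictly increasing, and $\sigma_{i-1}(x)<n<\sigma_{i+1}(x)$. So by~\eqref{eq-const}, each $x\in\Omega_\lambda$ lies in $A_l$ for exactly one $l$ with $|l-i|\le K$, and lies in $A_l^-\cup A_l^+$ for all the others.

\begin{lemma}\label{lem-near}
The following hold uniformly for $|l-i|\le K$.
\newline\textbf{a)} $1_{A_l^-\cup A_l^+}\sup_{[0,R]}|Z_l|\to0$ in probability.
\newline\textbf{b)} $\int_{A_l}\cH(Z_l)\,d\nu=\nu(A_l)\,\E\cH(W)+o(1)$ for every bounded Lipschitz function $\cH:\cD\to\R$.
\end{lemma}

\begin{proof}
Let $c_l=b_l\lambda^H/B(\lambda)$. By~\eqref{eq-adm} and~\eqref{eq-near}, $c_l\to1$. On $\Omega_\lambda\cap A_l^-$, it follows from~\eqref{eq-const} and~\eqref{eq-D} that
\[
\sup\nolimits_{[0,R]}|Z_l|\le2c_lV_l\,2^{(s'-n)H}\le2c_lV_l\,2^{-H\sqrt V}\to0 .
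\]

It remains to consider $A_l^+\cup A_l$, where $s'\ge n+\sqrt V$. Condition on $x$ being in the tower. Then $t_0$ is uniformly distributed and independent of $e$. By (D3), the conditional law of $w_e$ given $(t_0,s,s')$ is that of $W$.

Given $(s,s')$, the probability that $[t_0,t_0+\lambda R]$ is not contained in a single $s'$-cell is at most $\lambda R2^{-s'}\le R2^{-\sqrt V}$. Given also $t_0$, the $s'$-cell containing $t_0$ is discarded with probability $\Pr(\diam W([0,1])>V_l)$, since $W$ is $H$-sssi. This tends to zero, because c\`adl\`ag paths are locally bounded. Outside these two events,
\[
Z_l=c_l\,(Z^{s}-Z^{s'})\ \text{ on }[0,R],\qquad\text{where}\quad Z^s(t)=\frac{w_e^{[s]}(t_0+\lambda t)-w_e^{[s]}(t_0)}{\lambda^H}.
\]

We now use the $H$-sssi property again, shifting time to the last multiple of $2^s$ before $t_0$ and then rescaling by $\lambda$. Given $(t_0,s,s')$, this yields
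\begin{equation}\label{eq-law}
Z^s=_d W^\delta(\delta'+\cdot)-W^\delta(\delta'),\qquad \delta=2^s/\lambda,\quad\delta'=(t_0\bmod 2^s)/\lambda .
\end{equation}
The same holds with $s'$ in place of $s$.

Suppose that $\delta\ge2^{\sqrt V}$. Then $\delta'+R\le\delta$ except with probability at most $R2^{-\sqrt V}$. In that case the path in~\eqref{eq-law} equals $tW(\delta)/\delta$ on $[0,R]$, and $W(\delta)/\delta=_d\delta^{H-1}W(1)$. As $H<1$, this tends to zero in probability. Thus $Z^{s'}$ is negligible on $A_l^+\cup A_l$, and $Z^s$ is negligible on $A_l^+$. This proves (a).

On $A_l$, we have $\delta=2^s/\lambda\le2^{-\sqrt V}$. By~\eqref{eq-law}, Lemma~\ref{lem-interp} and dominated convergence, the conditional expectation of $\cH(c_lZ^s)$ given $(t_0,s,s')$ tends to $\E\cH(W)$, uniformly on $A_l$. Since $R$ is arbitrary, (b) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-layers}]
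Let $\cH:\cD\to\R$ be bounded and Lipschitz. The sets $A_l\cap\Omega_\lambda$, $|l-i|\le K$, partition $\Omega_\lambda$, and $\nu(\Omega_\lambda)\to1$. By Lemmas~\ref{lem-far} and~\ref{lem-near},
\[
\int_\Omega\cH(W_\lambda)\,d\nu=\sum_{|l-i|\le K}\int_{A_l}\cH(Z_l)\,d\nu+o(1)=\E\cH(W)+o(1).
\]
Hence $W_\lambda\weak{\nu}W$. Now apply Lemma~\ref{lem-strong}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-meas}]
For a flow, take $G_l=G_l^0$ in Proposition~\ref{prop-layers}. Condition~\eqref{eq-G1} holds by~\eqref{eq-G0}.

For a transformation, apply this to the suspension flow with roof function $1$ to obtain an observable $\psi$, and put $\phi(x)=\int_0^1\psi(x,s)\,ds$. Then $\psi_t(x,s)=\phi_t(x)+O(1)$ uniformly, so $\phi$ realises $(W,B)$.
\end{proof}

\section{Proof of Theorem~\ref{thm-smooth}}\label{sec-smooth}

From now on, $u_t$ is the horocycle flow on $(S,\nu)$, and $f_t$ is the flow generated by~\eqref{eq-flow}.

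\subsection{Smooth layers for the horocycle flow}

Call $g:S\to\R^d$ a \emph{tame series} if
\begin{equation}\label{eq-tame}
g=\sum_{j\ge2}g^{(j)}\circ a_j,\qquad\text{where}\quad \sup_{j\ge2}\, j^{\,k}\|g^{(j)}\|_{C^k}<\infty\ \text{ for every }k\ge0 .
\end{equation}
Thus each $C^k$ norm of $g^{(j)}$ decays faster than any power of $j$. The sum is continuous, but in general not differentiable, since the derivative of $a_j$ has size $2^j$.

\begin{lemma}\label{lem-horo}
There is a tame series $g$ with mean zero that realises $(W,B)$ for the map $u_1$.
\end{lemma}

\begin{proof}
\emph{Step 1: models at unit scale.} For each integer $V\ge2$, choose a uniformly distributed Borel function $\zeta_V:S\to\{0,\dots,V-1\}$ such that
\[
\nu\big(x:\ \zeta_V(u_tx)=\zeta_V(x)\text{ for all }|t|\le2^{V^2}\big)\ge1-1/V .
\]
To do so, start with a partition of $S$ into $V$ sets of equal measure with null boundaries. Its labelling function is constant along sufficiently short horocycle arcs through most points. Compose it with $a_s$ for large $s$ and use~\eqref{eq-comm}.

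For $V'\in\{V,V+1\}$, carry out the construction in Subsection~\ref{sec-layers} with $J_l=0$, $V_l=V$ and $b_l=1$, and with $\zeta_V$ and $V+\zeta_{V'}\circ a_V$ in place of $\sigma_l$ and $\sigma_{l+1}$. This gives a tower of height $2^{3V}$ with base $E_{V,V'}$, sample paths $w_e$ for $e\in E_{V,V'}$, and a function $\Gamma^0=\Gamma^0_{V,V'}$ satisfying
\[
|\Gamma^0|\le V2^{2V},\qquad|\dot\Gamma^0|\le2V2^{2V}.
\]

\emph{Step 2: smoothing the models.} Put $p^0=\Gamma^0-\dot\Gamma^0$. Integration by parts gives $\Gamma^0=\int_0^\infty e^{-t}p^0\circ u_t\,dt$. Choose $p\in C^\infty(S,\R^d)$ with $|p|\le3V2^{2V}$ and $\|p-p^0\|_{L^1}\le2^{-V^2-1}$, and define
\[
\Gamma_{V,V'}=\Gamma=\int_0^\infty e^{-t}\,p\circ u_t\,dt .
\]
The derivatives of $u_t$ of each order grow polynomially in $t$, so $\Gamma$ is $C^\infty$. Also $\dot\Gamma=\Gamma-p$. Since $6V\le2^{2V}$, we obtain
\begin{equation}\label{eq-Gamma}
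|\Gamma|\le2^{4V},\qquad|\dot\Gamma|\le2^{4V},\qquad\|\dot\Gamma-\dot\Gamma^0\|_{L^1}\le2^{-V^2}.
\end{equation}

\emph{Step 3: transport to all scales.} The functions $\Gamma_{V,V'}$ have been chosen without reference to the sequence $(V_l)$. We may therefore take an admissible sequence growing so slowly that $\Gamma_l=\Gamma_{V_l,V_{l+1}}$ satisfies
\begin{equation}\label{eq-slow}
\|\Gamma_l\|_{C^{V_l}}\le l\quad\text{for all large }l .
\end{equation}
Define
\[
\sigma_l=J_l+\zeta_{V_l}\circ a_{J_l},\qquad E_l=a_{-J_l}E_{V_l,V_{l+1}},
\]
and assign to $e\in E_l$ the path $t\mapsto2^{J_lH}w_{a_{J_l}e}(2^{-J_l}t)$. By~\eqref{eq-comm} and self-similarity of $W$, these data satisfy (D1)--(D3), and the resulting layer is
\[
G_l^0=B(2^{J_l})\,\Gamma^0_{V_l,V_{l+1}}\circ a_{J_l}.
\]
By~\eqref{eq-comm} and~\eqref{eq-Gamma}, the functions $G_l=B(2^{J_l})\,\Gamma_l\circ a_{J_l}$ satisfy~\eqref{eq-G1} and~\eqref{eq-G2}. So by Proposition~\ref{prop-layers}, $\psi=\sum_l\dot G_l$ realises $(W,B)$ for the flow $u_t$. As $\psi$ is bounded,
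\[
g=\int_0^1\psi\circ u_t\,dt=\sum_{l\ge0}(G_l\circ u_1-G_l)
\]
realises $(W,B)$ for the map $u_1$. It has mean zero.

By~\eqref{eq-comm}, $g=\sum_jg^{(j)}\circ a_j$, where
\[
g^{(J_l)}=B(2^{J_l})\,\big(\Gamma_l\circ u_{2^{-J_l}}-\Gamma_l\big)
\]
and $g^{(j)}=0$ for the other values of $j$. For each fixed $k$, \eqref{eq-potter} and~\eqref{eq-slow} give
\[
\|g^{(J_l)}\|_{C^k}\ll B(2^{J_l})\,2^{-J_l}\|\Gamma_l\|_{C^{k+1}}\ll J_l\,2^{-\epsilon J_l}.
\]
Hence $g$ is tame.
\end{proof}

\subsection{The induced system}

The first component of $X_0$ is $\beta+2y_2^2\beta'$, which is positive except at the origin. Also $\Psi$ is constant along trajectories in the square, and $\Psi=y_2$ outside the unit disc. Hence for $\theta\ne0$, the trajectory of $X_0$ starting at $(-2,\theta)$ follows the curve $\Psi=\theta$ and reaches $(2,\theta)$ after a finite time $r(\theta)$. We call this a \emph{passage}. The passages fill $Y$ up to a null set. Since $Y$ has area $16$, the mean of $r$ over $\T$ is $4$.

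By~\eqref{eq-rho}, $h$ is nondecreasing on the \emph{incoming half} $y_1\le0$ of a passage. If $0<|\theta|\le2^{-5/2}$, then the passage crosses $y_1=0$ at $y_2^5=\theta$. So
\begin{equation}\label{eq-depth}
h\text{ increases from $0$ to }|\theta|^{-2/5}\text{ along the incoming half.}
\end{equation}

For $(y,z)\in M$ with $y\neq0$, define
\[
x=a_{-h(y)}z .
\]
Recall that $\kappa=X_0h$, and that $h=0$ where $b\ne0$. It follows that along the flow $f_t$,
\[
\frac{dx}{dt}=b(y_1)\,U(x).
\]
Thus $x$ is constant while $y_1\le1$, and it is replaced by $u_1x$ at the end of the passage. Consequently, the first return map to the section $\{y_1=-2\}=\T\times S$ is
\[
F(\theta,x)=(\theta+\omega,\,u_1x),
\]
and $(f_t,\mu)$ is isomorphic to the special flow over $F$ with roof function $r$. The map $F$ is the product of an irrational rotation and a mixing map, both of zero entropy. So $F$ is ergodic with zero entropy. Hence $f_t$ is ergodic, and it has zero entropy by Abramov's formula.

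For $\phi:M\to\R^d$, define the induced version $\Phi$ and the excursion bound $\Phi^*$ on $\T\times S$ by
\[
\Phi=\int_0^r\phi\circ f_t\,dt,\qquad\Phi^*=\int_0^r|\phi|\circ f_t\,dt .
\]

\subsection{Smoothing by inducing}

\begin{lemma}[\textbf{Tame series are induced from smooth observables}]\label{lem-induce}
Let $g$ be a tame series. Then there are $\phi\in C^\infty(M,\R^d)$ and a bounded function $\chi:\T\times S\to\R^d$ such that $\Phi^*$ is bounded and
\[
g(x)=\Phi(\theta,x)+\chi(F(\theta,x))-\chi(\theta,x)\qquad\text{for }\theta\ne0 .
\]
\end{lemma}

\begin{proof}
Say that a family of functions indexed by $j$ (and possibly by $m$) is \emph{polynomially bounded} if, for each $k$, the $C^k$ norms are $\ll j^{C_k}$ for some constant $C_k$.

\emph{Step 1: moving the $j$'th term to the deep passages.} Let $I_j\subset\T$ be the interval $|\theta|<(j+2)^{-5/2}$. Choose a polynomially bounded family of functions $q_j:\T\to[0,1]$, with $q_j$ supported in $I_j$ and equal to $1$ on the middle half of $I_j$. Since $\omega/4=\sqrt2$ is badly approximable, there are integers $m_j\ll j^{5/2}$ such that
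\[
Q_j(\theta)=\sum_{0\le m<m_j}q_j(\theta+m\omega)\ge1\qquad\text{for all }\theta\in\T .
\]
For $0\le m<m_j$, put $p_{j,m}(\theta)=q_j(\theta)/Q_j(\theta-m\omega)$. These functions take values in $[0,1]$, are supported in $I_j$, and are polynomially bounded. Moreover $\sum_mp_{j,m}(\theta+m\omega)=1$. Define
\[
\Phi^{(j,m)}(\theta,x)=p_{j,m}(\theta)\,g^{(j)}(a_ju_{-m}x),\qquad\Phi^{(j)}=\sum_{0\le m<m_j}\Phi^{(j,m)} .
\]
Then $\sum_m\Phi^{(j,m)}(F^m(\theta,x))=g^{(j)}(a_jx)$. Hence
\begin{equation}\label{eq-cob}
g^{(j)}\circ a_j=\Phi^{(j)}+\chi^{(j)}\circ F-\chi^{(j)},\qquad\chi^{(j)}=\sum_{0\le m'<m<m_j}\Phi^{(j,m)}\circ F^{m'} .
\end{equation}
We have $|\chi^{(j)}|\le m_j^2|g^{(j)}|_\infty$, which is summable by~\eqref{eq-tame}. So $\chi=\sum_j\chi^{(j)}$ is bounded.

\emph{Step 2: reading the $j$'th term where $h$ is close to $j$.} Let $\varrho\ge0$ be a smooth function supported in $(0,1)$ with integral $1$. For $y\neq0$, define
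\[
\phi^{(j)}(y,z)=1_{\{y_1<0\}}\,\varrho(h-j)\,\kappa\sum_{0\le m<m_j}p_{j,m}(\Psi)\;g^{(j)}\big(u_{-2^{-j}m}\,a_{j-h}\,z\big),
\]
where $h$, $\kappa$ and $\Psi$ are evaluated at $y$, and put $\phi^{(j)}(0,z)=0$.

The support of $\phi^{(j)}$ lies in $\{j<h<j+1,\ \Psi\in I_j\}$. By~\eqref{eq-depth}, this set does not meet $\{y_1=0\}$. So the indicator function is locally constant near the support, and $\phi^{(j)}$ is $C^\infty$. On the support we have $h=|y|^{-2}<j+1$, so the derivatives of $h$ are polynomially bounded there. The times $j-h$ and $2^{-j}m$ are bounded, uniformly in $j$ and $m$. Therefore
\[
\|\phi^{(j)}\|_{C^k}\ll j^{C_k}\,\|g^{(j)}\|_{C^k}\qquad\text{for each }k .
\]
By~\eqref{eq-tame}, the series $\phi=\sum_{j\ge2}\phi^{(j)}$ converges in $C^k(M)$ for every $k$.

\emph{Step 3: the induced version.} On the incoming half of the passage starting at $(\theta,x)$, we have $\Psi=\theta$ and $z=a_hx$. By~\eqref{eq-comm},
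\[
u_{-2^{-j}m}\,a_{j-h}\,z=a_ju_{-m}x .
\]
Hence along the incoming half,
\[
\phi^{(j)}=\varrho(h-j)\,\frac{dh}{dt}\;\Phi^{(j)}(\theta,x),
\]
while $\phi^{(j)}=0$ on the rest of the passage. If $\theta\notin I_j$, then $\Phi^{(j)}(\theta,x)=0$. If $\theta\in I_j$, then by~\eqref{eq-depth} the function $\varrho(h-j)\,dh/dt$ is nonnegative and has integral $1$ over the incoming half. In both cases, $\phi^{(j)}$ has integral $\Phi^{(j)}(\theta,x)$ over the passage, and $|\phi^{(j)}|$ has integral at most $m_j|g^{(j)}|_\infty$. Summing over $j$, we find that $\Phi^*$ is bounded and $\Phi=\sum_j\Phi^{(j)}$. The result now follows from~\eqref{eq-cob}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-smooth}]
Ergodicity and zero entropy were proved above. Let $g$ be given by Lemma~\ref{lem-horo}, and let $\phi$ be given by Lemma~\ref{lem-induce}. Since $g$ has mean zero, so do $\Phi$ and $\phi$.

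For a starting point $(\theta,x)$ on the section, define the lap number
\[
N_t=\max\Big\{N\ge0:\ \sum_{m=0}^{N-1}r(\theta+m\omega)\le t\Big\}.
\]
Since $\Phi^*$ and $\chi$ are bounded, we have for almost every $\theta$
\[
\phi_t(\theta,x)=\sum_{m=0}^{N_t-1}g(u_mx)+O(1),
\]
uniformly in $(\theta,x)$ and $t$. By the ergodic theorem, $N_{\lambda t}/\lambda\to t/4$ locally uniformly for almost every $\theta$. Hence by Lemmas~\ref{lem-horo} and~\ref{lem-time}, if $(\theta,x)$ is uniformly distributed on $\T\times S$, then
\[
\Big(\frac{\phi_{\lambda t}}{B(\lambda)}\Big)_{t\ge0}\Longrightarrow W(\cdot/4)=_d4^{-H}W .
\]
Moving the starting point along the flow by time at most $1$ changes $\phi_t$ by $O(1)$. So the same convergence holds for the normalised restriction of $\mu$ to $\{-2\le y_1\le-1\}$. By Lemma~\ref{lem-strong}, the observable $4^H\phi$ realises $(W,B)$.
\end{proof}

\section{Examples}\label{sec-ex}

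We list some special cases of Theorem~\ref{thm-smooth}, and then pass from the flow $f_t$ to a chaotic diffeomorphism.

\begin{example}[Long-range dependence]\rm
Fractional Brownian motion of any Hurst index $H\in(0,1)$ is $H$-sssi with continuous paths. So for a suitable $C^\infty$ observable, $\lambda^{-H}\phi_{\lambda t}$ converges to it weakly in the locally uniform topology. This covers subdiffusion ($H<\frac12$) as well as superdiffusion ($H>\frac12$). The same applies to the Rosenblatt and other Hermite processes~\cite{Taq79}, and to linear fractional $\alpha$-stable motion with $1/\alpha<H<1$~\cite{ST94}.
\end{example}

\begin{example}[Stable L\'evy processes with zero entropy]\rm
Every mean zero $\alpha$-stable L\'evy process in $\R^d$ with $\alpha\in(1,2)$ is $\frac1\alpha$-sssi. Hence the limit theorem of~\cite{MZ15} occurs for a smooth flow of zero entropy, with any prescribed spectral measure. In particular, the limit can be isotropic.
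\end{example}

\begin{example}[Homogenisation]\rm
Let $W$ be $H$-sssi with continuous paths, and let $\phi$ realise $W$ with $B(\lambda)=\lambda^H$. Given a Lipschitz vector field $a$ on $\R^d$, consider the fast-slow system
\[
\frac{dq}{dt}=a(q)+\varepsilon^{H-1}\phi(f_{t/\varepsilon}p),\qquad q(0)=q_0,
\]
where $p$ is distributed according to $\mu$. Then $q(t)=q_0+\int_0^ta(q(s))\,ds+\varepsilon^H\phi_{t/\varepsilon}(p)$. The solution of this integral equation depends continuously on its last term. So, as in~\cite{MS11}, $q$ converges weakly as $\varepsilon\to0$ to the solution of $dQ=a(Q)\,dt+dW$, $Q(0)=q_0$. In particular, differential equations driven by additive fractional Brownian motion are limits of deterministic fast-slow systems with smooth fast dynamics.
\end{example}

For the last step, we use the following theorem of Burns \& Wilkinson~\cite[Theorem~0.1]{BW10}. A $C^2$ volume-preserving diffeomorphism which is partially hyperbolic, centre bunched and essentially accessible has the Kolmogorov property. Here an \emph{accessibility class} is a maximal set of points that can be joined by paths made of finitely many pieces of strong stable and strong unstable leaves. \emph{Essentially accessible} means that each measurable union of accessibility classes has measure $0$ or $1$. We verify accessibility with the usual quadrilateral argument, cf.~\cite{KK96}.

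Let $L=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\T^2=\R^2/\Z^2$, with stable and unstable eigenvectors $e^s$ and $e^u$. For $\varepsilon>0$, put $\tau(v)=\varepsilon(2+\cos2\pi v_1)$ and define
\[
T:\T^2\times M\to\T^2\times M,\qquad T(v,p)=(Lv,\,f_{\tau(v)}p).
\]
This is a $C^\infty$ diffeomorphism of a closed $7$-manifold, and it preserves ${\rm Lebesgue}\times\mu$.

\begin{lemma}\label{lem-K}
For small $\varepsilon>0$, the map $T$ is partially hyperbolic and has the Kolmogorov property.
\end{lemma}

\begin{proof}
Partial hyperbolicity and centre bunching are $C^1$-open conditions, and they hold for $L\times{\rm id}$. Hence they hold for $T$ when $\varepsilon$ is small.

If $v'\in v+\R e^s$, put $\Delta=\sum_{n\ge0}(\tau(L^nv)-\tau(L^nv'))$. The forward orbits of $(v,p)$ and $(v',f_\Delta p)$ approach each other at the contraction rate of $L$, so these points lie on the same strong stable leaf. If $v'\in v+\R e^u$, the corresponding statement for strong unstable leaves holds with $\Delta=-\sum_{n<0}(\tau(L^nv)-\tau(L^nv'))$.

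Travel in this way around the parallelogram with vertices $v$, $v+se^s$, $v+se^s+te^u$ and $v+te^u$. This leads from $(v,p)$ to $(v,f_{\Delta(v,s,t)}p)$, where
\begin{multline*}
\Delta(v,s,t)=\sum_{n\in\Z}\Big(\tau(L^nv)-\tau(L^n(v+se^s))\\
+\tau(L^n(v+se^s+te^u))-\tau(L^n(v+te^u))\Big).
\end{multline*}
The series converges locally uniformly. Only the term $n=0$ contributes to the Fourier coefficient of $\Delta(\cdot,s,t)$ at $(1,0)$, and this coefficient is
\[
\tfrac12\varepsilon\,\big(1-e^{2\pi ise^s_1}\big)\big(1-e^{2\pi ite^u_1}\big).
\]
It is nonzero for small $s,t\ne0$. So $\Delta(v,s,t)\ne0$ for some $v$, $s$ and $t$. Since $\Delta(v,s,0)=0$, the time shifts produced by loops based at this $v$ contain a nondegenerate interval. They form a subgroup of $\R$, so they are all of $\R$.

Any two points of $\T^2$ are joined by a stable segment followed by an unstable segment. It follows that every union of accessibility classes has the form $\T^2\times E$ with $E$ invariant under the flow $f_t$. As $f_t$ is ergodic, $T$ is essentially accessible, and~\cite{BW10} applies.
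\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-LSV-free}]
\end{proof}

\vspace{-6ex}

\noindent Let $T$ be as in Lemma~\ref{lem-K}. Clearly (a) implies (b), and (b) implies (c) by Proposition~\ref{prop-nec}.

Assume (c). By Theorem~\ref{thm-smooth}, there is a $C^\infty$ mean zero observable $\tilde\phi$ on $M$ that realises $W$ for the flow $f_t$, with $B(\lambda)=\lambda^H$. Define
\[
\phi(v,p)=(2\varepsilon)^{-H}\int_0^{\tau(v)}\tilde\phi(f_sp)\,ds .
\]
This observable is $C^\infty$ and has mean zero. Writing $\tau_n=\sum_{j=0}^{n-1}\tau\circ L^j$, we have
\[
\phi_n(v,p)=(2\varepsilon)^{-H}\,\tilde\phi_{\tau_n(v)}(p).
\]
The function $\tau$ is positive with mean $2\varepsilon$. So by the ergodic theorem, $\tau_{\lfloor nt\rfloor}/n\to2\varepsilon t$ locally uniformly for almost every $v$. By Lemma~\ref{lem-time}, $n^{-H}\phi_{\lfloor nt\rfloor}$ converges weakly in $\cD$ to $(2\varepsilon)^{-H}W(2\varepsilon\,\cdot)=_dW$. This proves (a), and completes the proof of Theorem~\ref{thm-main}.\ \rule{0.5em}{0.5em}

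\begin{remark}
The same proof works for any regularly varying normalisation of index $H\in(0,1)$. By Lemma~\ref{lem-strong}, the convergence in Theorem~\ref{thm-main}(a) holds for every absolutely continuous initial distribution.
\end{remark}

\end{document}
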